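\documentclass{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[proposition]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\dA}{\mathbb A}
\newcommand{\dC}{\mathbb C}
\newcommand{\dF}{\mathbb F}
\newcommand{\dG}{\mathbb G}
\newcommand{\dP}{\mathbb P}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\rH}{\mathrm H}
\newcommand{\rR}{\mathrm R}
\newcommand{\tH}{\widetilde{\mathrm H}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dlog}{dlog}

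\begin{document}

\title[Artin vanishing for non-affine varieties]{Artin vanishing and \'etale cohomological dimension for non-affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F20 (primary), 14C20, 14F17, 14G17, 14J26 (secondary)}

\begin{abstract}
We show that Artin's vanishing theorem does not characterize affine varieties over any algebraically closed field. Over every such field, including $\overline{\dF}_p$, there is a smooth rational surface that has only constant regular functions and on which no constructible sheaf has cohomology above the dimension of its support. Over the complex numbers, non-affine examples were available from Stein theory; our argument is algebraic and also gives examples that are not Stein.

We express the \'etale cohomological dimension of an arbitrary variety through the Zariski cohomology of the boundaries of absolute integral closures. From this formula we determine the \'etale cohomological dimension of every smooth surface, and we classify the smooth surfaces that satisfy Artin vanishing.
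\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $U$ be a variety over an algebraically closed field $k$. If $U$ is affine, Artin's theorem \cite[Expos\'e XIV, Corollaire 3.2]{SGA4} gives
\begin{equation}\label{eq:AV}
\rH^i(U,\cF)=0\quad\text{for } i>\dim\Supp\cF
\end{equation}
for every constructible torsion sheaf $\cF$. We say that a variety with this property \emph{satisfies Artin vanishing}. By Serre's criterion, the corresponding vanishing for coherent sheaves characterizes affine varieties. The problem studied here is whether \eqref{eq:AV} does so as well. An affirmative answer would be the first case of a conjecture of Lyubeznik \cite[p.~147]{Ly02}, according to which the \'etale cohomological dimension of $U$ is at least $\dim U+\cd(U)$, where $\cd$ denotes the coherent cohomological dimension.

Over $\dC$ the answer is negative for an analytic reason. Stein manifolds satisfy \eqref{eq:AV} \cite[Theorem 10.3.8]{KS}, and Serre found a non-affine surface whose analytification is Stein \cite[Chapter VI, \S3]{Ha}. This says nothing about positive characteristic. There, wild ramification produces many more sheaves, and the reductions of Serre's surface contain complete curves, so that they violate \eqref{eq:AV}. To our knowledge the problem has remained open in every positive characteristic.

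We answer it in the negative over every algebraically closed field, and we determine what Artin vanishing does characterize. The characterization is topological in arbitrary dimension and geometric for smooth surfaces.

\subsection{Results for surfaces}

\begin{theorem}[Theorem \ref{th:exist}]\label{0th:main}
Over every algebraically closed field $k$, there is a smooth rational surface $U$ with $\cO(U)=k$ that satisfies Artin vanishing.
\end{theorem}

The vanishing is deduced from the following classification.

\begin{theorem}[Corollary \ref{co:surface}]\label{0th:surface}
Let $X$ be a smooth projective surface, $D\subseteq X$ a nonempty reduced divisor, and $U=X-D$. Then $U$ satisfies Artin vanishing if and only if the following three conditions hold:
\begin{enumerate}
\item $U$ contains no complete curve;
\item the intersection matrix of the components of $D$ is not negative definite;
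\item $\rH^1_c(U,\dZ/2)=0$.
\end{enumerate}
\end{theorem}

The prime $2$ in condition (3) depends neither on the characteristic nor on the coefficients of the sheaves. Theorem \ref{th:surface} computes more generally the \'etale cohomological dimension of every smooth surface.

\subsection{Results in arbitrary dimension}

For an integral variety $Z$, choose an integral compactification $\overline Z$, and let $\overline Z^+$ be its normalization in an algebraic closure of $k(Z)$. Let $\partial Z^+\subseteq\overline Z^+$ be the inverse image of $\overline Z-Z$, with the \emph{Zariski} topology.

\begin{theorem}[Theorem \ref{th:formula}]\label{0th:formula}
Let $U$ be a nonempty variety and $\ell$ a prime invertible in $k$. The $\ell$-cohomological dimension of $U$ is the maximum of $2\dim Z-1-i$, taken over the integral closed subvarieties $Z\subseteq U$ and the integers $i\ge-1$ such that $\tH^i(\partial Z^+,\dF_\ell)\ne0$.
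\end{theorem}

Thus $U$ satisfies Artin vanishing if and only if, for all $Z$ and all $\ell$ invertible in $k$, the space $\partial Z^+$ has no reduced cohomology modulo $\ell$ in degrees less than $\dim Z-1$.

Theorem \ref{0th:main} has the following consequences.

\begin{corollary}[Corollary \ref{co:open}]
Over every algebraically closed field, there is a non-affine open immersion $j$ into a normal affine threefold such that $\rR j_*$ is exact for the perverse t-structures.
\end{corollary}

\begin{corollary}[Corollary \ref{co:gap}]\label{0co:gap}
Over every algebraically closed field and for every $n$, there is a smooth rational variety $W$ of dimension $n$ that satisfies Artin vanishing and has $\cd(W)\ge\lfloor n/2\rfloor$.
\end{corollary}

We do not give a geometric classification in dimension at least $3$, and we do not know whether $\lfloor n/2\rfloor$ is the largest possible value.

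\subsection{Relation with earlier work}

\'Etale cohomological dimension was studied systematically by Lyubeznik \cite{Ly93}. Work on his conjecture has concentrated on open subsets of projective and affine spaces. Varbaro \cite{Va} proves it for complements of smooth subvarieties of $\dP^n_\dC$, and reports an unpublished counterexample of Lyubeznik in positive characteristic. See also Kummini--Walther \cite{KW}, and Tsakiris--Varbaro \cite{TV}, who bring up non-affine Stein varieties in this connection. Open subsets of projective space cannot give Theorem \ref{0th:main}, because those that satisfy Artin vanishing are affine (Remark \ref{re:regular}).

For arbitrary $U$, the inequality in Lyubeznik's conjecture already fails for the blow-up of $\dA^2$ at a point, which has \'etale cohomological dimension $2$. That failure comes from the exceptional curve, and it disappears when supports are taken into account as in \eqref{eq:AV}. Corollary \ref{0co:gap} shows that taking supports into account does not restore the inequality.

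Three of our tools are due to others. The acyclicity of absolute integral closures goes back to Artin \cite{Ar71} and Gabber, and was brought to bear on perverse sheaves by Bhatt \cite[Proposition 3.10]{Bh}. Lemma \ref{le:three} is a form of a known fibration criterion for disjoint divisors; see \cite{To00} and \cite{BPS}. Finally, Totaro \cite{To09} discovered curves of self-intersection zero over $\overline{\dF}_p$ no multiple of which moves. Our surfaces in positive characteristic are variants of his, and the mechanism of \S\ref{ss:formal} is his: a normal bundle of order divisible by $p$, and obstructions linked by Frobenius. We give that construction in full, since we need to know that no curve at all is disjoint from the boundary.

\subsection{Structure of the article}

In Chapter \ref{ch:formula}, we prove the formula for cohomological dimension and record two permanence properties of Artin vanishing.

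In Chapter \ref{ch:surfaces}, we apply the formula to smooth surfaces.

In Chapter \ref{ch:examples}, we construct the surfaces of Theorem \ref{0th:main} and deduce the corollaries.

\subsection{Conventions and notation}

\begin{itemize}
\item The field $k$ is algebraically closed. A \emph{variety} is a separated scheme of finite type over $k$. Curves and surfaces are integral.

\item We fix a prime $\ell$ invertible in $k$, put $\Lambda\coloneqq\dF_\ell$, and trivialize Tate twists. Constructible sheaves are \'etale sheaves of $\Lambda$-vector spaces. Supports are understood to be closed.

\item For a nonempty variety $U$, we let $\cd_\ell(U)\le2\dim U$ be the largest $m$ such that $\rH^m(U,\cF)\ne0$ for some constructible $\cF$.

\item We say that $U$ satisfies Artin vanishing \emph{at $\ell$} if $\cd_\ell(T)\le\dim T$ for all nonempty closed $T\subseteq U$. In characteristic $p$, the vanishing \eqref{eq:AV} holds for $p$-torsion sheaves on every variety \cite[Expos\'e X, Corollaire 5.2]{SGA4}. Hence Artin vanishing is equivalent to Artin vanishing at every $\ell$ invertible in $k$.

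\item The reduced cohomology of the empty space is $\Lambda$, placed in degree $-1$.
\end{itemize}

\section{Boundaries of absolute integral closures}\label{ch:formula}

This chapter deals with varieties of any dimension. In \S\ref{ss:lemmas}, we relate the space $\partial Z^+$ to constructible sheaves on $Z$. In \S\ref{ss:formula}, we prove Theorem \ref{0th:formula}. In \S\ref{ss:permanence}, we discuss direct images and products.

\subsection{Preliminary lemmas}\label{ss:lemmas}

The first lemma is well known; compare \cite[Proposition 3.10]{Bh}.

\begin{lemma}\label{le:acyclic}
Let $S$ be a normal integral scheme with algebraically closed function field, and let $\eta$ be the inclusion of its generic point.
\begin{enumerate}
\item For every closed subscheme $T$ of $S$, the \'etale and the Zariski cohomology of $T$ with coefficients in $\Lambda$ agree.
\item We have $\rR\Gamma(S,\Lambda)=\Lambda$ and $\rR\eta_*\Lambda=\Lambda$.
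\end{enumerate}
\end{lemma}

\begin{proof}
Every monic polynomial over a local ring of $S$ splits into linear factors. Hence the local rings of $S$, and those of $T$, are strictly Henselian. The derived direct image of $\Lambda$ from the \'etale site to the Zariski site of $T$ is therefore $\Lambda$, which gives (1). A constant sheaf on an irreducible space is flasque, so $\rR\Gamma(S,\Lambda)=\Lambda$. Every strict localization of $S$ has the same function field as $S$, so the stalks of $\rR\eta_*\Lambda$ are the cohomology of an algebraically closed field.
\end{proof}

\begin{notation}\label{no:V}
Let $Z$ be an integral variety, and let $\bar\eta\colon\Spec\overline{k(Z)}\to Z$ be its geometric generic point. We let $\mathcal V(Z)$ be the cofiltered category of \'etale morphisms $g\colon V\to Z$ equipped with a lift of $\bar\eta$, where $V$ is affine, connected and smooth over $k$. A morphism $(V',g')\to(V,g)$ induces a trace map $g'_!\Lambda\to g_!\Lambda$, which is surjective at $\bar\eta$.
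\end{notation}

\begin{lemma}\label{le:colimit}
Let $Z$ be an integral variety of dimension $d$. For every $m$ we have
\[
\tH^{2d-1-m}(\partial Z^+,\Lambda)\simeq\varinjlim_{(V,g)\in\mathcal V(Z)}\rH^m(Z,g_!\Lambda)^\vee,
\]
where the transition maps are dual to those induced by the trace maps. In particular, the left-hand side does not depend on $\overline Z$.
\end{lemma}

\begin{proof}
Since $V$ is smooth of dimension $d$, the Verdier dual of $g_!\Lambda$ is $\rR g_*\Lambda[2d]$. Thus
\[
\rH^m(Z,g_!\Lambda)^\vee\simeq\rH^{2d-m}_c(Z,\rR g_*\Lambda),
\]
and traces correspond to pullbacks. The limit of the schemes $V$ is the spectrum of the separable closure of $k(Z)$, so $\varinjlim\rR^bg_*\Lambda=\rR^b\bar\eta_*\Lambda$ for all $b$. Cohomology with compact support commutes with filtered colimits. Hence the colimit in the statement is $\rH_c^{2d-m}(Z,\rR\bar\eta_*\Lambda)$.

Let $\pi\colon\overline Z^+\to\overline Z$ be the projection, and let $j$ be the inclusion of $\pi^{-1}(Z)$ in $\overline Z^+$. As $\pi$ is integral, $\pi_*$ is exact and commutes with base change \cite[Expos\'e VIII, Corollaire 5.6]{SGA4}. By Lemma \ref{le:acyclic}(2), the extension by zero of $\rR\bar\eta_*\Lambda$ to $\overline Z$ is $\pi_*j_!\Lambda$. The colimit is therefore $\rH^{2d-m}(\overline Z^+,j_!\Lambda)$. We conclude by the long exact sequence of the pair $(\overline Z^+,\partial Z^+)$ and Lemma \ref{le:acyclic}.
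\end{proof}

\subsection{The formula for cohomological dimension}\label{ss:formula}

\begin{theorem}\label{th:formula}
For every nonempty variety $U$,
\[
\cd_\ell(U)=\max\bigl\{2\dim Z-1-i\ \big|\ Z\subseteq U\text{ integral and closed},\ \tH^i(\partial Z^+,\Lambda)\ne0\bigr\}.
\]
\end{theorem}

\begin{proof}
If $\tH^i(\partial Z^+,\Lambda)\neq0$, then Lemma \ref{le:colimit} provides a constructible sheaf $g_!\Lambda$ on $Z$ with nonzero cohomology in degree $2\dim Z-1-i$. This proves the inequality $\ge$.

For the other inequality, put $m\coloneqq\cd_\ell(U)$. Then $\rH^m(U,-)$ is right exact on constructible sheaves. Choose a reduced closed subvariety $Z\subseteq U$ that is minimal among those carrying a constructible sheaf $\cF$ with $\rH^m(Z,\cF)\neq0$. Right exactness and minimality give the following property.
\begin{itemize}
\item[$(*)$] A map of constructible sheaves on $Z$ that is surjective at some geometric generic point of $Z$ induces a surjection on $\rH^m$.
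\end{itemize}
Indeed, its cokernel is supported on a proper closed subset.

Let $\bar\eta$ be a geometric generic point of an irreducible component $Z_1$ of $Z$. The stalk $\cF_{\bar\eta}$ is generated by finitely many sections over a connected, affine and smooth \'etale neighborhood $g\colon V\to Z$ of $\bar\eta$. They define a map $(g_!\Lambda)^{\oplus r}\to\cF$, and $(*)$ shows that $\rH^m(Z,g_!\Lambda)\ne0$. Since $g_!\Lambda$ is supported on $Z_1$, minimality gives $Z=Z_1$.

By $(*)$ again, all trace maps of Notation \ref{no:V} are surjective on $\rH^m$. So the direct system of Lemma \ref{le:colimit} has injective transition maps and a nonzero term. Therefore $\tH^{2\dim Z-1-m}(\partial Z^+,\Lambda)\ne0$.
\end{proof}

For an integral variety $X$ and a finite extension $L$ of $k(X)$, we write $X_L$ for the normalization of $X$ in $L$. For a closed subset $D\subseteq X$, we write $D_L\subseteq X_L$ for its inverse image.

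\begin{corollary}\label{co:second}
Let $X$ be a complete integral variety of dimension $n$, let $D\subsetneq X$ be a nonempty closed subset, and put $U\coloneqq X-D$. Then $\cd_\ell(U)\le2n-1$. Equality holds if and only if $D_L$ is disconnected for some finite extension $L$ of $k(X)$.
\end{corollary}

\begin{proof}
In Theorem \ref{th:formula}, a subvariety $Z\ne U$ contributes at most $2n-2$. The space $\partial U^+$ is the limit of the nonempty Noetherian spaces $D_L$, with finite surjective transition maps. It is therefore nonempty, and it is disconnected if and only if some $D_L$ is.
\end{proof}

\subsection{Direct images and products}\label{ss:permanence}

We use the middle perversity. By the definition of ${}^p\mathrm D^{\le0}$, a variety $W$ satisfies Artin vanishing at $\ell$ if and only if $\rR\Gamma(W,-)$ is right t-exact on $\mathrm D^b_c(W,\Lambda)$.

\begin{proposition}\label{pr:permanence}
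Suppose that $W$ satisfies Artin vanishing at $\ell$.
\begin{enumerate}
\item For every morphism of varieties $f\colon W\to Y$, the functor $\rR f_*$ is right t-exact.
\item If $W'$ satisfies Artin vanishing at $\ell$, then so does $W\times W'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use two results from \cite[4.1.1, 4.1.6]{BBD}. First, the direct image by an affine morphism is right t-exact. Thus every variety affine over $W$ satisfies Artin vanishing at $\ell$. Second, a complex $K\in\mathrm D^b_c(Y,\Lambda)$ belongs to ${}^p\mathrm D^{\le0}$ if $\rH^i(V,K)=0$ for all $i>0$ and all affine $V$ \'etale over $Y$.

For such a $V$, the variety $W\times_YV$ is affine over $W$, because $Y$ is separated. This proves (1). Likewise $W\times V$ is affine over $W$ for every affine $V$ \'etale over $W'$. So the direct image by $W\times W'\to W'$ is right t-exact, which proves (2).
\end{proof}

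\section{Cohomological dimension of surfaces}\label{ch:surfaces}

Throughout this chapter, $X$ is a smooth projective surface, $D\subseteq X$ is a nonempty reduced divisor with components $D_i$, and $U\coloneqq X-D$. Every non-complete smooth surface has this form. In \S\ref{ss:nef}, we collect three facts about nef divisors. In \S\ref{ss:class}, we use them to decide when $D$ becomes disconnected in a finite cover.

\subsection{Nef divisors on the boundary}\label{ss:nef}

We use the Hodge index theorem in the following form: two nef classes that are numerically nonzero and orthogonal have square zero and are numerically proportional.

\begin{lemma}\label{le:perron}
Suppose that $D$ is connected and not negative definite. Then there is an effective divisor $P$ with support $D$ such that either $P\cdot D_i>0$ for all $i$, or $P\cdot D_i=0$ for all $i$. In particular, $P$ is nef.
\end{lemma}

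\begin{proof}
The matrix $(D_i\cdot D_j)$ is symmetric and irreducible, and its off-diagonal entries are nonnegative. By the Perron--Frobenius theorem, its largest eigenvalue $\lambda$ is simple and has an eigenvector with positive entries. We have $\lambda\ge0$ by assumption. If $\lambda=0$, the eigenvector can be taken rational. If $\lambda>0$, we replace it by a nearby rational vector. It remains to clear denominators.
\end{proof}

\begin{lemma}\label{le:function}
Suppose that $D$ is connected and is the support of an effective divisor $P$ with $P\cdot D_i=0$ for all $i$. Then every nonconstant $g\in\cO(U)$ defines a proper morphism $U\to\dA^1$.
\end{lemma}

\begin{proof}
The polar divisor $G_\infty$ of $g$ is nonzero and supported on $D$. For general $c\in k$, the divisor $G_c$ of zeros of $g-c$ has no component in $D$. As $P\cdot G_c=P\cdot G_\infty=0$, it is disjoint from $D$. Thus $g$ extends to a morphism $X\to\dP^1$ whose restriction to $D$ misses $c$. Since $D$ is complete and connected, its image is a point, which must be $\infty$. Hence $U=g^{-1}(\dA^1)$.
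\end{proof}

\begin{lemma}\label{le:three}
Let $P_1,P_2,P_3$ be nonzero, effective and nef divisors on a smooth projective surface $Y$, whose supports are connected and pairwise disjoint. Then $\Supp P_3$ is the support of a fiber of a surjective morphism from $Y$ to a smooth projective curve.
\end{lemma}

\begin{proof}
The $P_j$ have square zero and are numerically proportional. After replacing $P_1$ and $P_2$ by multiples, we may assume that $A\coloneqq\cO_Y(P_1-P_2)$ is algebraically equivalent to zero. We first construct a nonconstant morphism $\alpha$ from $Y$ to a projective variety that contracts $\Supp P_3$.

If $A$ is torsion, we take the pencil spanned by linearly equivalent multiples of $P_1$ and $P_2$. Otherwise, let $\Gamma$ be the normalization of $\Supp P_3$. The restriction map $\Pic^0(Y)_{\mathrm{red}}\to\Pic^0(\Gamma)$ kills the point $A$, which has infinite order. Its kernel therefore contains a nonzero abelian subvariety $B$. The composite $\alpha\colon Y\to\operatorname{Alb}(Y)\to B^\vee$ is nonconstant. It contracts every component of $\Gamma$, since the induced map from the Jacobian of that component to $B^\vee$ is dual to zero.

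The pullback by $\alpha$ of an ample class is nef, numerically nonzero and orthogonal to $P_3$, so it has square zero. Hence $\alpha(Y)$ is a curve. In the Stein factorization of $\alpha$, the divisor $P_3$ lies in a fiber and has square zero. By Zariski's lemma, its support is that whole fiber.
\end{proof}

\subsection{The classification}\label{ss:class}

\begin{theorem}\label{th:surface}
We have $\cd_\ell(U)=3$ if one of the following conditions holds:
\begin{enumerate}
\item[(a)] $D$ is negative definite;
\item[(b)] there is a proper morphism $U\to\dA^1$;
\item[(c)] $D_L$ is disconnected for some separable extension $L$ of $k(X)$ of degree at most $2$.
\end{enumerate}
Otherwise $\cd_\ell(U)=2$. In particular, $\cd_\ell(U)$ does not depend on $\ell$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the intersection of $U$ with a smooth curve in $X$ of large genus, and let $j$ be the inclusion of $U-\Gamma$. The map $\rH^1(U,\Lambda)\to\rH^1(\Gamma,\Lambda)$ is not surjective, so $\rH^2(U,j_!\Lambda)\neq0$. By Corollary \ref{co:second}, it remains to show that some $D_L$ is disconnected if and only if (a), (b) or (c) holds. We may assume $D$ connected, since otherwise (c) holds with $L=k(X)$.

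Assume (a). By \cite[Corollary 6.12]{Ar70}, there is a proper birational morphism $X\to X'$ to a normal algebraic space that contracts $D$ to a point $x$ and is an isomorphism elsewhere. Let $(V_0,v)$ be a connected affine \'etale neighborhood of $x$. Choose $h\in\cO(V_0)$ with $h(v)\ne0$ that vanishes to order one along some prime divisor. Inverting $h$ and adjoining an $\ell$-th root of it, we obtain an integral affine scheme $V$, \'etale over $X'$, with at least two points above $x$. Put $L\coloneqq k(V)$. By Zariski's main theorem, $V\times_{X'}X$ is an open subscheme of $X_L$. It meets $D_L$ in at least two disjoint copies of $D$. Each copy is open in $D_L$, and it is closed because it is complete. So $D_L$ is disconnected.

Assume (b), and let $g\colon U\to\dA^1$ be proper. Put $L\coloneqq k(X)(u)$, where $u+u^{-1}=g$. Then $u$ defines a proper nonconstant morphism $X_L-D_L\to\dG_m$. Let $Y\to X_L$ be the normalized closure of the graph of $u$ in $X_L\times\dP^1$. By properness, the inverse image of $D_L$ in $Y$ is $u^{-1}(0)\amalg u^{-1}(\infty)$. Since $Y\to X_L$ is proper with connected fibers, $D_L$ is disconnected.

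Conversely, suppose that (a) fails and that $D_L$ has $m\ge2$ connected components for some $L$. Enlarging $L$, we may assume that it is normal over $k(X)$. Let $P$ be as in Lemma \ref{le:perron}. Let $Y\to X_L$ be a resolution of singularities, and let $\pi\colon Y\to X$ be the projection. As the resolution has connected fibers, we have $\pi^*P=P_1+\dots+P_m$, where the $P_j$ are nonzero effective divisors with disjoint connected supports. Each $P_j$ is nef, because $\pi^*P$ is. Hence $P_j^2=0$ for all $j$. It follows that $P^2=0$, so that $P\cdot D_i=0$ for all $i$.

Suppose that $m\ge3$. By Lemma \ref{le:three}, there is a nonconstant regular function on $Y-\Supp P_3$. It gives a nonconstant regular function on the normal surface $X_L-D_L$, which is finite over $U$. The coefficients of its minimal polynomial over $k(X)$ lie in $\cO(U)$ and are not all constant. By Lemma \ref{le:function}, (b) holds.

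Suppose that $m=2$. The group $G\coloneqq\operatorname{Aut}(L/k(X))$ acts transitively on the fibers of $X_L\to X$. Since $D$ is connected, $G$ acts transitively on the two components of $D_L$. Their common stabilizer $H$ has index $2$, so it corresponds to a separable quadratic subextension $L'$. The fibers of $X_L\to X_{L'}$ are the orbits of $H$. Thus the two components have disjoint images, and $D_{L'}$ is disconnected. So (c) holds.
\end{proof}

\begin{corollary}\label{co:surface}
The surface $U$ satisfies Artin vanishing if and only if it contains no complete curve, $D$ is not negative definite, and $\rH^1_c(U,\dZ/2)=0$. In that case, either $U$ is affine or $\cO(U)=k$.
\end{corollary}

\begin{proof}
A variety of dimension one satisfies Artin vanishing if and only if it contains no complete curve. So $U$ satisfies Artin vanishing if and only if it contains no complete curve and $\cd_\ell(U)=2$ for all $\ell$. Assume that $U$ contains no complete curve. This excludes condition (b) of Theorem \ref{th:surface}, and we need to show that (c) is equivalent to $\rH^1_c(U,\dZ/2)\neq0$.

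By the long exact sequence of the pair $(X,D)$, the group $\rH^1_c(U,\dZ/2)$ is nonzero if and only if $D$ is disconnected or some connected \'etale double cover of $X$ splits over $D$. Either condition implies (c). Conversely, suppose that $D$ is connected and that $D_L$ is disconnected for a separable quadratic extension $L$. The involution of $X_L$ exchanges the two components of $D_L$, so it has no fixed point on $D_L$. Hence the branch locus of $X_L\to X$ is disjoint from $D$. By the purity of the branch locus, it is a union of complete curves, so it is empty. Thus $X_L$ is a connected \'etale double cover that splits over $D$.

For the last assertion, $D$ is connected and we take $P$ as in Lemma \ref{le:perron}. If $P\cdot D_i>0$ for all $i$, then $P$ is ample by Nakai's criterion, and $U$ is affine. Otherwise $\cO(U)=k$ by Lemma \ref{le:function}.
\end{proof}

\section{Non-affine varieties with Artin vanishing}\label{ch:examples}

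In view of Corollary \ref{co:surface}, Theorem \ref{0th:main} will follow from the next proposition.

\subsection{Reduction to a statement on curves}

\begin{proposition}\label{pr:pair}
There exist a smooth projective rational surface $X$ over $k$ and a curve $D\subseteq X$ with $D^2=0$ that meets every curve in $X$.
\end{proposition}

We prove it in characteristic zero in \S\ref{ss:zero}, and in positive characteristic in \S\ref{ss:formal} and \S\ref{ss:quartic}. The consequences in higher dimension are drawn in \S\ref{ss:complements}.

\begin{theorem}\label{th:exist}
There is a smooth rational surface $U$ over $k$ with $\cO(U)=k$ that satisfies Artin vanishing.
\end{theorem}

\begin{proof}
Take $U\coloneqq X-D$ for a pair as in Proposition \ref{pr:pair}. As $X$ is simply connected and $D$ is connected, we have $\rH^1_c(U,\dZ/2)=0$. So $U$ satisfies Artin vanishing by Corollary \ref{co:surface}. Since $U$ contains no complete curve, Lemma \ref{le:function} gives $\cO(U)=k$.
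\end{proof}

\subsection{Characteristic zero}\label{ss:zero}

The following construction is classical.

\begin{proof}[Proof of Proposition \ref{pr:pair} in characteristic zero]
Let $C\subseteq\dP^2$ be a nodal cubic, and identify its smooth locus with $\dG_m$, taking a flex as the origin. Let $t_1,\dots,t_9\in\dG_m(k)$ be nine distinct prime numbers. Let $X$ be the blow-up of $\dP^2$ at these points, and let $D$ be the strict transform of $C$. Then $D^2=0$, and $D$ meets the exceptional curves. A curve disjoint from $D$ would be the strict transform of a plane curve cutting out on $C$ a nonzero effective divisor $\sum m_i[t_i]$. This would give $\prod t_i^{m_i}=1$, which is impossible.
\end{proof}

\begin{remark}
Over $\dC$, one may instead blow up nine $\dZ$-linearly independent points of a smooth cubic, with the same result. For almost all choices, the normal bundle of $D$ satisfies a Diophantine condition. By a theorem of Arnol'd \cite{Arn} (see also \cite{Ue}), a neighborhood of $D$ is then biholomorphic to a neighborhood of the zero section in this unitary flat line bundle. Hence $U$ contains a compact real hypersurface foliated by complex curves. By the maximum principle, $U$ carries no strictly plurisubharmonic function. Thus Artin vanishing does not even imply that $U$ is Stein.
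\end{remark}

\subsection{Formal functions in positive characteristic}\label{ss:formal}

Over $\overline{\dF}_p$, every line bundle of degree zero on a curve is torsion, so the preceding argument is not available. Following Totaro \cite{To09}, we look at the formal neighborhood of the curve instead.

Let $k$ have characteristic $p>0$. Let $D$ be a smooth projective curve on a smooth surface $X$, with ideal sheaf $I$ and normal bundle $N$. Assume that $N$ has finite order $m$, and that \emph{$p$ divides $m$}.

\begin{notation}\label{no:xi}
Fix a nowhere vanishing section $\bar t$ of $I^m/I^{m+1}=N^{-m}$. Cover $D$ by finitely many affine open subsets $X_a$ of $X$ on which $I$ has a generator $w_a$ and $\bar t$ lifts to a generator $t_a=u_aw_a^m$ of $I^m$. We have
\[
t_a/t_b=1+\xi_{ab},\qquad\xi_{ab}\in I.
\]
The $\xi_{ab}$ define a class $\xi\in\rH^1(D,N^{-1})$. Their $p^v$-th powers define its image $F^v\xi\in\rH^1(D,N^{-p^v})$ under the $v$-th power of the absolute Frobenius.

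Since $p$ divides $m$, we have $\dlog t_a=\dlog u_a$. The restrictions of these forms to $D$ glue to a form $\nu\in\rH^0(D,\Omega^1_D)$, which depends only on the pair $(D,N)$.
\end{notation}

\begin{lemma}\label{le:first}
The form $\nu$ is nonzero. If $\xi=0$, then $\nu$ lifts to $\rH^0(D,\Omega^1_X|_D)$.
\end{lemma}

\begin{proof}
If $\nu=0$, then $u_a|_D=v_a^p$ for units $v_a$. By the uniqueness of $p$-th roots, the sections $v_aw_a^{m/p}$ glue to a trivialization of $N^{-m/p}$. This contradicts the definition of $m$.

If $\xi=0$, we may shrink the $X_a$ around $D$ and multiply the $t_a$ by units in $1+I$ so that $t_a/t_b\in1+I^2$. Then $\dlog u_a-\dlog u_b$ lies in $I\Omega^1_X$. So the forms $\dlog u_a$ glue to a section of $\Omega^1_X|_D$ lifting $\nu$.
\end{proof}

\begin{lemma}\label{le:formal}
If $F^v\xi\ne0$ for all $v\ge0$, then every regular function on the formal completion of $X$ along $D$ is constant.
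\end{lemma}

\begin{proof}
Let $\delta\colon\mathcal C^0\to\mathcal C^1$ be the first differential of the \v Cech complex of the completed structure sheaf, for the covering $(X_a)$. This complex is complete and separated for the filtration by powers of $I$, and its $i$-th graded piece is the \v Cech complex of $N^{-i}$. A nonzero cochain has a \emph{level}, which is its order of vanishing along $D$, and a \emph{symbol}, which is its image in the corresponding graded piece.

For $n\ge0$, put $\tau_n\coloneqq(t_a^n)_a\in\mathcal C^0$. The space $\rH^0(D,N^{-i})$ is spanned by the symbol of $\tau_n$ if $i=mn$, and it is zero if $m$ does not divide $i$. Choose a complement $B_i$ to it in the $i$-th graded piece of $\mathcal C^0$. By successive approximation, every $\alpha\in\mathcal C^0$ is a convergent sum
\[
\alpha=\sum_{n\ge0}c_n\tau_n+\sum_{i\ge0}\beta_i,\qquad c_n\in k,
\]
where each $\beta_i$ either vanishes or has level $i$ and symbol in $B_i$. In the second case, $\delta\beta_i$ has level $i$, and its symbol is a nonzero coboundary.

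For $n\ge1$, write $n=n'p^v$ with $n'$ prime to $p$, and put $\lambda(n)\coloneqq mn+p^v$. Then
\[
t_a^n-t_b^n=t_b^n\bigl((1+\xi_{ab}^{p^v})^{n'}-1\bigr)\equiv n't_b^n\xi_{ab}^{p^v}\pmod{I^{\lambda(n)+1}}.
\]
So $\delta\tau_n$ has level $\lambda(n)$, and the cohomology class of its symbol is $\pm n'\bar t^{\,n}F^v\xi\ne0$. Since $p$ divides $m$, the $p$-adic valuation of $\lambda(n)$ is $v$. It follows that $\lambda$ is injective.

Suppose that $\alpha$ is not a multiple of $\tau_0$. Let $e$ be the least element of
\[
\{\lambda(n)\mid n\ge1,\ c_n\ne0\}\cup\{i\mid\beta_i\ne0\}.
\]
The image of $\delta\alpha$ in the $e$-th graded piece receives a contribution from at most one $\tau_n$, and possibly from $\beta_e$. If some $\tau_n$ contributes, this image has a nonzero cohomology class. Otherwise it is the symbol of $\delta\beta_e$. In both cases $\delta\alpha\ne0$.
\end{proof}

\subsection{Plane quartics over finite fields}\label{ss:quartic}

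In this section $k=\overline{\dF}_p$, except at the very end. The general curve of genus $3$ is ordinary \cite{Ko} and is not hyperelliptic. We may therefore fix a smooth plane quartic $C$ whose Jacobian $J$ has a point $N_0$ of order $p$. Recall that $\Omega^1_C\simeq\cO_C(1)$.

\begin{lemma}\label{le:N}
There is a line bundle $N\in J(k)$ with the following properties:
\begin{enumerate}
\item the order of $N$ is divisible by $p$;
\item $|N(1)|$ is a pencil without base points;
\item $F^v\colon\rH^1(C,N^{-1})\to\rH^1(C,N^{-p^v})$ is injective for all $v\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of Raynaud \cite[Th\'eor\`eme 4.1.1]{Ra}, there is a closed subset $\Theta\subsetneq J$ such that $\rH^0(C,A\otimes(F_*\cO_C/\cO_C))=0$ for all $A\notin\Theta$. For such $A$, the map $F\colon\rH^1(C,A)\to\rH^1(C,A^p)$ is injective. Thus (3) holds if $N^{-p^v}\notin\Theta$ for all $v\ge0$. By Riemann--Roch, (2) holds if $N$ does not lie on the surface $\Sigma\subseteq J$ formed by the classes $\cO_C(x-y)$.

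Let $r\ne p$ be a prime. A closed subset $W\subsetneq J$ contains $O(r^4)$ points of $J[r]$, the implied constant depending only on $W$. To see this, we may assume $W$ irreducible of dimension $w\le2$. Take $w$ general divisors through the origin in a symmetric very ample linear system $|H|$. Their inverse images under multiplication by $r$ have class $r^2H$, contain $J[r]$, and meet $W$ in a finite set. B\'ezout's theorem gives the bound.

We look for $N$ of the form $N_0\otimes A$ with $A\in J[r]$. Then (1) holds. For $v\ge1$ we have $N^{-p^v}=A^a$ for some $a\in(\dZ/r)^\times$. So it suffices that
\[
N_0\otimes A\notin\Sigma,\qquad(N_0\otimes A)^{-1}\notin\Theta,\qquad A^a\notin\Theta\quad\text{for all }a\in(\dZ/r)^\times.
\]
These conditions exclude $O(r^5)$ of the $r^6$ points of $J[r]$, so they can be met when $r$ is large.
\end{proof}

Fix such an $N$, and put $M\coloneqq N^{-1}(4)$. It has degree $16$, so $\dim\rH^0(C,M)=14$. For a nonzero section $s$ of $M$ with reduced divisor $Z$, let $X_s$ be the blow-up of $\dP^2$ along $Z$, and let $D_s\simeq C$ be the strict transform of $C$. Its normal bundle is $\cO_C(4)(-Z)\simeq N$. In particular, $D_s^2=0$.

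\begin{lemma}\label{le:s}
There is a proper linear subspace $R\subsetneq\rH^0(C,M)$ with the following property. For every $s\notin R$ with reduced divisor, all regular functions on the formal completion of $X_s$ along $D_s$ are constant.
\end{lemma}

\begin{proof}
Let $\nu\ne0$ be the form attached to $(C,N)$ in Notation \ref{no:xi}. Let $\kappa\in\rH^1(C,\cO_C(-4))$ be its image under the connecting map of the conormal sequence
\[
0\to\cO_C(-4)\to\Omega^1_{\dP^2}|_C\to\Omega^1_C\to0.
\]
The middle term embeds in $\cO_C(-1)^{\oplus3}$ and so has no sections. Hence $\kappa\neq0$. Let $R$ be the kernel of the map
\[
\rH^0(C,M)\to\rH^1(C,N^{-1}),\qquad s\mapsto s\kappa.
\]

We check that $R$ is a proper subspace. By Serre duality, $\kappa$ is a nonzero linear form on $\rH^0(C,\cO_C(5))$. So it suffices to show that the multiplication map
\[
\rH^0(C,M)\otimes\rH^0(C,N(1))\to\rH^0(C,\cO_C(5))
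\]
is surjective. By Lemma \ref{le:N}(2), there is an exact sequence
\[
0\to M\otimes N^{-1}(-1)\to M\otimes\rH^0(C,N(1))\to\cO_C(5)\to0.
\]
Its first term has degree $12$, hence has vanishing $\rH^1$. This gives the surjectivity.

Now let $s\notin R$ have reduced divisor. Pullback of differentials maps the conormal sequence of $C\subseteq\dP^2$ to that of $D_s\subseteq X_s$. It is the identity on $\Omega^1_C$, and on the conormal bundles it is the map $\cO_C(-4)\to N^{-1}$ given by $s$. Thus the obstruction to lifting $\nu$ to a section of $\Omega^1_{X_s}|_{D_s}$ is $s\kappa\ne0$. By Lemma \ref{le:first}, the class $\xi$ of the pair $(X_s,D_s)$ is nonzero. We conclude by Lemma \ref{le:N}(3) and Lemma \ref{le:formal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:pair} in positive characteristic]
Let $\dF_q$ be a large finite field over which $C$ and $N$ are defined. The unramified characters of $C/\dF_q$ that are nontrivial on $J(\dF_q)$ have $L$-functions which are polynomials of degree $4$ satisfying the Riemann hypothesis \cite{We}. By the orthogonality of characters, the number of closed points of $C/\dF_q$ of degree $16$ and of class $M$ is
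\[
\frac{q^{16}}{16\cdot\#J(\dF_q)}+O(q^8)\sim\frac{q^{13}}{16}.
\]
Only $O(q^{12})$ divisors defined over $\dF_q$ come from sections in $R$. So for large $q$ there is a section $s\notin R$ whose divisor consists of $16$ distinct points, permuted transitively by $\operatorname{Gal}(k/\dF_q)$. Put $X\coloneqq X_s$ and $D\coloneqq D_s$. This pair is defined over $\dF_q$.

Let $H$ be the pullback to $X$ of a line, and let $E$ be the sum of the $16$ exceptional curves. The Galois invariant part of $\Pic(X)$ is $\dZ H\oplus\dZ E$. We have $D\sim4H-E$, and $(aH-bE)\cdot D=4a-16b$. So every invariant class orthogonal to $D$ is an integral multiple of $D$.

Suppose that some curve in $X$ is disjoint from $D$, and let $\Gamma$ be the sum of its Galois conjugates. Then $\Gamma$ is disjoint from $D$, and $\Gamma\sim bD$ for some $b\ge1$. A rational function with divisor $bD-\Gamma$ is regular near $D$, vanishes on $D$, and is nonzero. This contradicts Lemma \ref{le:s}, and proves the proposition over $\overline{\dF}_p$.

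For an arbitrary algebraically closed field of characteristic $p$, we extend scalars. A complete curve in the base change of $X-D$ would spread out over a variety over $\overline{\dF}_p$, and would then specialize to a complete curve in $X-D$.
\end{proof}

\subsection{Complements}\label{ss:complements}

Let $k$ be arbitrary again, and let $U=X-D$ be the surface of Theorem \ref{th:exist}.

\begin{corollary}\label{co:open}
There exist a normal affine threefold $V$ and a non-affine open immersion $j\colon W\to V$ such that $\rR j_*\colon\mathrm D^b_c(W,\Lambda)\to\mathrm D^b_c(V,\Lambda)$ is t-exact for every $\ell$.
\end{corollary}

\begin{proof}
Let $A$ be an ample line bundle on $X$, and put $V\coloneqq\Spec\bigoplus_{n\ge0}\rH^0(X,A^n)$. The complement of the vertex is a $\dG_m$-torsor over $X$. Let $W$ be its restriction to $U$. Being affine over $U$, it satisfies Artin vanishing. Hence $\rR j_*$ is right t-exact by Proposition \ref{pr:permanence}(1), and it is left t-exact because $j$ is an open immersion. If $j$ were affine, then $W$ and $U=W/\dG_m$ would be affine, contrary to $\cO(U)=k$.
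\end{proof}

\begin{remark}\label{re:regular}
The singularity of $V$ is necessary. Let $j\colon W\to V$ be a dense open immersion with $V$ smooth and $\rR j_*$ t-exact, and let $T$ be a component of $V-W$ of codimension $c$. By purity, $\rR^{2c-1}j_*\Lambda$ is nonzero at the generic point of $T$. Right t-exactness then gives $2c-1\le c$. So $V-W$ is a divisor, and $j$ is affine. Together with Proposition \ref{pr:permanence}(1), this shows that an open subset of $\dP^n$ satisfying Artin vanishing is affine.
\end{remark}

\begin{corollary}\label{co:gap}
For every $n\geq0$, there is a smooth rational variety $W$ of dimension $n$ that satisfies Artin vanishing and has $\cd(W)\ge\lfloor n/2\rfloor$.
\end{corollary}

\begin{proof}
Put $r\coloneqq\lfloor n/2\rfloor$ and $W\coloneqq U^r\times\dA^{n-2r}$. Then $W$ satisfies Artin vanishing by Proposition \ref{pr:permanence}(2). By Serre's criterion, there is a coherent sheaf $\mathcal G$ on $U$ with $\rH^1(U,\mathcal G)\ne0$. The K\"unneth formula gives $\rH^r(W,\mathcal G^{\boxtimes r}\boxtimes\cO)\ne0$.
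\end{proof}

\begin{thebibliography}{SGA4}

\bibitem[Arn]{Arn} V.~I. Arnol'd, \emph{Bifurcations of invariant manifolds of differential equations and normal forms in neighborhoods of elliptic curves}, Funct. Anal. Appl. \textbf{10} (1976), 249--259.

\bibitem[Ar70]{Ar70} M.~Artin, \emph{Algebraization of formal moduli. II. Existence of modifications}, Ann. of Math. (2) \textbf{91} (1970), 88--135.

\bibitem[Ar71]{Ar71} M.~Artin, \emph{On the joins of Hensel rings}, Adv. Math. \textbf{7} (1971), 282--296.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Bh]{Bh} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BPS]{BPS} F.~Bogomolov, A.~Pirutka, and A.~M. Silberstein, \emph{Families of disjoint divisors on varieties}, Eur. J. Math. \textbf{2} (2016), 917--928.

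\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[Ko]{Ko} N.~Koblitz, \emph{$p$-adic variation of the zeta-function over families of varieties defined over finite fields}, Compositio Math. \textbf{31} (1975), 119--218.

\bibitem[KW]{KW} M.~Kummini and U.~Walther, \emph{\'Etale cohomological dimension, a conjecture of Lyubeznik and bounds for arithmetic rank}, arXiv:1011.6648.

\bibitem[Ly93]{Ly93} G.~Lyubeznik, \emph{\'Etale cohomological dimension of algebraic varieties}, Ann. of Math. (2) \textbf{137} (1993), 71--128.

\bibitem[Ly02]{Ly02} G.~Lyubeznik, \emph{A partial survey of local cohomology}, in: Local cohomology and its applications, Lecture Notes in Pure and Appl. Math. 226, Dekker, 2002, 121--154.

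\bibitem[Ra]{Ra} M.~Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France \textbf{110} (1982), 103--125.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Lecture Notes in Math. 269, 270, 305, Springer, 1972--1973.

\bibitem[To00]{To00} B.~Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. \textbf{48} (2000), 611--624.

\bibitem[To09]{To09} B.~Totaro, \emph{Moving codimension-one subvarieties over finite fields}, Amer. J. Math. \textbf{131} (2009), 1815--1833.

\bibitem[TV]{TV} M.~C. Tsakiris and M.~Varbaro, \emph{\'Etale and quasicoherent cohomological dimensions of subspace arrangements}, arXiv:2606.20448.

\bibitem[Ue]{Ue} T.~Ueda, \emph{On the neighborhood of a compact complex curve with topologically trivial normal bundle}, J. Math. Kyoto Univ. \textbf{22} (1983), 583--607.

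\bibitem[Va]{Va} M.~Varbaro, \emph{On the arithmetical rank of certain Segre embeddings}, Trans. Amer. Math. Soc. \textbf{364} (2012), 5091--5109; arXiv:1007.5440.

\bibitem[We]{We} A.~Weil, \emph{Sur les courbes alg\'ebriques et les vari\'et\'es qui s'en d\'eduisent}, Hermann, 1948.

\end{thebibliography}

\end{document}
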